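\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\eHK}{e_{\mathrm{HK}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Fr}{Fr}

\title{Balanced Filtered Bundles and Wahl's Conjectures\\ on Local Chern Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

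\begin{document}
\maketitle

\begin{abstract}
We prove Wahl's conjectures on the local second Chern class, for bundles of any rank and any normal surface singularity in characteristic zero: the class is rational, and it satisfies the asymptotic Riemann--Roch formula. The proof constructs a canonical filtered extension across the exceptional curve by varying parabolic weights. We also show that, in dimension two, Hilbert--Kunz multiplicities have a rational limit as the characteristic tends to infinity, and are rational over finite fields.
\end{abstract}

\section{Introduction}

Let $(X,x)$ be a normal surface singularity over an algebraically closed field of characteristic zero. Let $Y\to X$ be a resolution with exceptional curve $E$, and let $F$ be a vector bundle of rank $r$ on $Y$. Wahl \cite{W1} for $r=2$, and Langer \cite{L1} in general, defined local Chern classes of $F$. The first is a $\QQ$-divisor $c_1(F)$ supported on $E$. The second is a real number $c_2(F)$, obtained as an infimum over all generically finite covers of $Y$. These classes are meant to control the local Euler characteristic
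\[
\chi_x(F):=\dim \bigl(H^0(Y\setminus E,F)/H^0(Y,F)\bigr)+\dim H^1(Y,F).
\]
We write $\ch_2(F)=\frac12c_1(F)^2-c_2(F)$.

\begin{Theorem}[Theorem~\ref{thm:RR} and Corollary~\ref{cor:wahl}]\label{thm:main}
\mbox{}
\begin{enumerate}
\item[(i)] The number $c_2(F)$ is rational. Its denominator is bounded in terms of $r$ and $(X,x)$.
\item[(ii)] As $n\to\infty$,
\[
\chi_x(\Sym^nF)=\frac{c_2(F)-c_1(F)^2}{(r+1)!}\,n^{r+1}+O(n^r).
\]
\item[(iii)] There is a constant $C$, depending only on $(X,x)$, such that for all $Y$ and $F$,
\[
\bigl|\chi_x(F)+\ch_2(F)-\tfrac12K_Y\cdot c_1(F)\bigr|\le C\rk F.
\]
\end{enumerate}
\end{Theorem}

The rationality in (i) and the formula (ii) are the conjectures of Wahl \cite{W1}. The formula in arbitrary rank was conjectured by Langer \cite{L1}. The definitions are recalled in Section~\ref{sec:def}.

\subsection{Chern classes on singular surfaces}

\subsubsection{Line bundles}

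Mumford \cite{Mum} defined intersection numbers on a normal surface by means of the negative definiteness of $(E_i\cdot E_j)$. A line bundle on $Y\setminus E$ has a unique extension to a $\QQ$-line bundle of degree zero on each exceptional curve, and $c_1(L)$ measures how far a given extension $L$ is from that one. The Riemann--Roch theorem for $\chi_x(L^{\otimes n})$ is well understood; see \cite{W1} and the references there.

\subsubsection{Bundles of higher rank}

Wahl introduced $c_2$ in order to extend the Miyaoka--Yau inequality to normal surfaces \cite{W1,W2}. Langer developed the theory in any rank \cite{L1}, and based on it his orbifold Euler numbers of log surfaces \cite{L2}. The conjectures were verified in these works in special cases, such as quotient singularities, and rank two bundles on a cone which come from the base curve. More recently, Langer \cite{L4} obtained a satisfactory theory in positive characteristic, where Frobenius pull backs replace symmetric powers. As far as we know, the general case in characteristic zero has remained open.

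We deduce Theorem~\ref{thm:main} from a version of Mumford's construction in any rank.

\begin{Theorem}[Theorem~\ref{thm:exist}]\label{thm:intro-flat}
Let $V$ be a vector bundle on $X\setminus\{x\}$. There are a finite cover $X'\to X$ and a resolution $Y'\to X'$ such that the pull back of $V$ extends to a vector bundle on $Y'$ which is semistable of degree zero on every exceptional curve.
\end{Theorem}

\subsubsection{Perturbation of filtered bundles}

The method comes from Mochizuki's proof of the Kobayashi--Hitchin correspondence \cite[Section~3.7]{Mo2}, and goes back to \cite{Mo1}. He refines the graded pieces of a filtered bundle along a divisor, moves the parabolic weights by a small $\epsilon$, and keeps track of the parabolic second Chern character. In his work the refinement is the weight filtration of a residue, and what matters is that $\ch_2$ changes little. We make the same perturbation along the exceptional curve, with a destabilizing subbundle as the refinement. Then $\ch_2$ increases to first order in $\epsilon$. We show that $\ch_2$ attains a maximum among all filtered extensions of $V$, and the maximum gives Theorem~\ref{thm:intro-flat}.

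Improving an extension by elementary transformations is the idea of Langton \cite{Lt}. Chen and Sun \cite{CS} used it to construct optimal extensions across the exceptional divisor of the blow up of a smooth point. Taher \cite{Ta} studied how parabolic Chern classes depend on the extension across the blow up of a multiple point of a curve. When $E$ is reducible, a modification along one component changes the stability condition on its neighbours. For this reason we optimize all the weights at once.

\subsection{Hilbert--Kunz multiplicities}

\subsubsection{The graded case}

Let $(R,\mathfrak m)$ be a two-dimensional Noetherian local ring of characteristic $p$, and let $I$ be an $\mathfrak m$-primary ideal. For $q=p^e$, let $I^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $I$. Monsky \cite{Mon} proved that $\eHK(I)=\lim_q q^{-2}\ell(R/I^{[q]})$ exists. Two basic questions are whether it is rational, and whether it converges as $p\to\infty$ when $R$ comes from characteristic zero; see \cite{Hu}.

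For homogeneous ideals in standard graded rings of dimension two, Brenner \cite{B1} and Trivedi \cite{T1} proved the rationality, and Trivedi \cite{T2} proved the convergence. Brenner, Li and Miller \cite{BLM} showed that $q=p$ already gives the limit. Over finite fields, Brenner \cite{B2} proved that the remainder is eventually periodic. All these results rest on Harder--Narasimhan filtrations on the projective curve. In higher dimensions $\eHK$ can be irrational \cite{B3}.

\subsubsection{The general case}

Our filtered bundles take the place of the Harder--Narasimhan filtration when there is no grading.

\begin{Theorem}[Section~\ref{sec:limit}]\label{thm:limit}
Let $R$ be a finitely generated $\CC$-algebra, $\mathfrak m$ a maximal ideal of height two, and $I$ an $\mathfrak m$-primary ideal. Choose a model of $(R,I)$ over a finitely generated subring $S\subset\CC$. There are a rational number $e_\infty(I)$, independent of the model, and a constant $C$ such that
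\[
|\eHK(I_s)-e_\infty(I)|\le Cp^{-2},\qquad p=\operatorname{char}k(s),
\]
for all closed points $s$ of a dense open subset of $\Spec S$. If $R_{\mathfrak m}$ is normal, the same estimate holds with $\eHK(I_s)$ replaced by $q^{-2}\ell(R_s/I_s^{[q]})$, for every $q=p^e$ with $e\geq1$.
\end{Theorem}

The exponent is optimal: the cone over the Fermat quartic has $\eHK(\mathfrak m)=3+p^{-2}$ for $p\equiv\pm3\pmod 8$ \cite{HM}.

\begin{Theorem}[Section~\ref{sec:finite}]\label{thm:finite}
Let $(R,\mathfrak m)$ be a two-dimensional Noetherian local ring of characteristic $p$ with finite residue field, and let $I$ be $\mathfrak m$-primary. Then $\eHK(I)$ is rational. If $R$ is complete and normal, then $\ell(R/I^{[p^e]})-\eHK(I)p^{2e}$ is eventually periodic in $e$.
\end{Theorem}

We make no claim about the rationality of $\eHK$ for general residue fields.

\section{Local Chern classes and filtered bundles}\label{sec:def}

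\subsection{Germs, resolutions and covers}

Let $k$ be an algebraically closed field. Its characteristic is arbitrary unless we say otherwise. Let $A$ be an excellent Henselian normal local $k$-algebra of dimension two with residue field $k$. This includes the local rings of complex analytic germs. Put $X=\Spec A$ and $U=X\setminus\{x\}$, where $x$ is the closed point.

A \emph{resolution} is a projective birational morphism $Y\to X$ with $Y$ regular. Let $E=\bigcup_iE_i$ be the reduced fibre over $x$. It is connected, it contains all closed points of $Y$, and $Y\setminus E=U$. We call $Y$ \emph{good} if $E$ is a simple normal crossing divisor in which two components meet at most once. The \emph{graph} of a good resolution means the matrix $(E_i\cdot E_j)$ together with the genera of the $E_i$. The symbol $K=K_Y$ is used only in intersections with exceptional divisors, so that $\chi(\cO_D)=-\frac12D\cdot(D+K)$ for effective exceptional $D$.

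A \emph{cover} is an $X$-morphism $\pi\colon Y'\to Y$, where $Y'$ is a resolution of the normalization of $X$ in a finite extension of its function field. Pull back multiplies intersection numbers by $\deg\pi$. Any two covers are dominated by a third one, which may be taken to be good.

An \emph{extension} of a vector bundle $V$ on $U$ is a vector bundle $F$ on $Y$ with an identification $F|_U=V$. Extensions exist, because reflexive sheaves on $Y$ are locally free. The \emph{slopes} of a bundle on a smooth projective curve are those of its Harder--Narasimhan filtration.

\subsection{Local Chern classes}

Let $F$ be a vector bundle of rank $r$ on $Y$. Then $c_1(F)$ is the unique $\QQ$-divisor supported on $E$ with $c_1(F)\cdot E_i=\deg F|_{E_i}$ for all $i$. It commutes with pull back by covers.

\begin{Definition}[\cite{W1,L1}]\label{def:c2}
Consider all covers $\pi\colon Y'\to Y$, and all filtrations of $\pi^*F$ by subbundles whose successive quotients are line bundles $L_1,\dots,L_r$. Set
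\[
c_2(F):=\inf\frac1{\deg\pi}\sum_{j<l}c_1(L_j)\cdot c_1(L_l).
\]
Equivalently, $\ch_2(F)=\sup\frac1{2\deg\pi}\sum_jc_1(L_j)^2$.
\end{Definition}

In characteristic zero, we call $F$ \emph{numerically flat} if it is semistable of degree zero on the normalization of each $E_i$. This property is preserved by duals, tensor products, symmetric powers and pull back by covers.

\subsection{Filtered bundles}

Let $Y$ be good, and let $V$ be a vector bundle of rank $r$ on $U$. We use the filtered bundles of \cite[Section~2.3]{Mo2}, always with rational weights. It is convenient to describe them by frames.

\subsubsection{Weighted frames}

A \emph{chart} is a Zariski neighbourhood $O$ of a closed point of $Y$ which meets only the components $E_i$ through that point, and on which these have equations $t_i$. A \emph{weighted frame} on $O$ is a frame $v_1,\dots,v_r$ of $V$ on $O\setminus E$, together with numbers $w_i(v_j)\in\QQ$ for each $E_i$ meeting $O$. Two weighted frames $v$ and $v'$, with $v'_j=\sum_lg_{lj}v_l$, are \emph{compatible} if
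\begin{equation}\label{eq:compat}
\ord_{E_i}(g_{lj})\ge w_i(v_l)-w_i(v'_j)
\end{equation}
for each $E_i$ meeting both charts, and if the same holds with $v$ and $v'$ exchanged.

A \emph{filtered bundle} $\cP$ over $V$ is a maximal family of pairwise compatible weighted frames whose charts cover $Y$. The associated lattices, in the notation of \cite{Mo2}, are $\cP_{\boldsymbol a}=\bigoplus_j\cO(\sum_i\lfloor a_i-w_i(v_j)\rfloor E_i)v_j$.

\subsubsection{Presentations}

A \emph{flagged extension} of $V$ is an extension $F$ with flags of subbundles
\[
0=F_{i,0}\subsetneq F_{i,1}\subsetneq\dots\subsetneq F_{i,n_i}=F|_{E_i}.
\]
Put $G_{i\alpha}=F_{i,\alpha}/F_{i,\alpha-1}$. A frame of $F$ on a chart is \emph{adapted} if each $F_{i,\alpha}$ is spanned there by a part of the frame. Adapted frames exist near every point. Indeed, at a node the two flags in the fibre have a common adapted basis; we extend it along the two branches and lift it to $Y$. The \emph{$i$-type} of a member of an adapted frame is the least $\alpha$ such that its restriction to $E_i$ lies in $F_{i,\alpha}$.

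A \emph{presentation} is a flagged extension with rational numbers $w=(w_{i\alpha})$ such that
\begin{equation}\label{eq:window}
w_{i1}\le w_{i2}\le\dots\le w_{in_i}\le w_{i1}+1 .
\end{equation}
We give the weight $w_{i\alpha}$ to the vectors of $i$-type $\alpha$. A transition coefficient $g_{lj}$ between adapted frames is regular, and it vanishes on $E_i$ if $v_l$ has larger $i$-type than $v'_j$. Hence \eqref{eq:compat} holds, and a presentation defines a filtered bundle.

A presentation is \emph{normalized} if $-1<w_{i1}<\dots<w_{in_i}\le0$. Every filtered bundle has a unique normalized presentation. To obtain it, replace $v_j$ by $\prod_it_i^{\lceil w_i(v_j)\rceil}v_j$, whose weights $w_i(v_j)-\lceil w_i(v_j)\rceil$ lie in $(-1,0]$. Then \eqref{eq:compat} says that the new frames glue to a bundle $F$, and that the vectors of weight at most a given number span a subbundle of $F|_{E_i}$.

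\subsubsection{Degrees of the graded pieces}

Fix a presentation, and let $S\subset G_{i\alpha}$ be a subbundle. If $E_j$ meets $E_i$ and $j\ne i$, the flag $F_{j,\bullet}$ induces a filtration on the fibre of $S$ at the node. Let $m_{j\beta}(S)$ be the dimension of its $\beta$-th graded piece. For all other $j$ put $m_{j\beta}(S)=0$. Set
\begin{equation}\label{eq:delta}
\delta(S):=\deg S-\sum_{j,\beta}w_{j\beta}\,m_{j\beta}(S)-w_{i\alpha}E_i^2\rk S .
\end{equation}
This is the parabolic degree of $S$, corrected by the normal bundle of $E_i$.

\begin{Definition}
Let $t\ge0$. A filtered bundle is \emph{$t$-bounded} if its normalized presentation satisfies
\[
\delta(S)\le t\rk S,\qquad \delta(G_{i\alpha})-\delta(S)\ge-t\rk(G_{i\alpha}/S)
\]
for all $i,\alpha$ and all subbundles $S\subset G_{i\alpha}$. It is \emph{balanced} if it is $0$-bounded, that is, if $\delta(G_{i\alpha})=0$ and $\delta(S)\le0$ for all such $S$.
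\end{Definition}

\subsection{The existence theorem}

\begin{Theorem}\label{thm:exist}
On every good resolution there is a balanced filtered bundle $\cP$ over $V$. If $\operatorname{char}k=0$, it is unique, and its pull back to a suitable cover is a numerically flat vector bundle.
\end{Theorem}

\subsubsection{Plan of the proof}

A full flag in the generic fibre of $V$ allows us to attach a number $\ch^\varphi(\cP)$ to each filtered bundle. It is at most zero because the intersection form is negative definite. For a fixed flagged extension it is a quadratic polynomial in the weights, and its partial derivatives are the numbers $-\delta(G_{i\alpha})$ (Proposition~\ref{prop:quad}). There are infinitely many flagged extensions, but only finitely many quadratic parts. So the maxima of these polynomials lie in a discrete set, and one of them is the largest. At that point no perturbation of the weights can increase $\ch^\varphi$, which means that $\cP$ is balanced.

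\section{Preliminaries}

\subsection{The relative Chern character}

Let $\varphi$ be a full flag in the generic fibre of $V$, and let $F$ be an extension of $V$. Then $\varphi$ is a rational section of the flag bundle of $F$. After blowing up closed points, it becomes a filtration by subbundles with line bundle quotients $L_1,\dots,L_r$. Set
\[
\ch^\varphi(F):=\frac12\sum_jc_1(L_j)^2\le0,\qquad u(F):=\chi_x(F)-\frac12K\cdot c_1(F).
\]
Neither number changes under further blow ups. For a cover $\pi$ we have $\ch^\varphi(\pi^*F)=\deg\pi\cdot\ch^\varphi(F)$.

\begin{Lemma}\label{lem:diff}
For two extensions $F,F'$ of $V$, the number $\ch(F,F'):=\ch^\varphi(F)-\ch^\varphi(F')$ equals $u(F')-u(F)$. In particular it is independent of $\varphi$, and it lies in $\frac12\ZZ$. If $F'\subset F$, then
\begin{equation}\label{eq:diff}
\ch(F,F')=\chi(F/F')+\tfrac12K\cdot\bigl(c_1(F)-c_1(F')\bigr).
\end{equation}
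\end{Lemma}

\begin{proof}
We may assume that $\varphi$ extends to both bundles. By comparing both with $F(-nE)$, we may also assume that $F'\subset F$. The long exact cohomology sequence gives $\chi_x(F')-\chi_x(F)=\chi(F/F')$. The graded pieces of $F'$ are $L_j'=L_j(-D_j)$ with $D_j$ effective and exceptional, and $F/F'$ is an iterated extension of the sheaves $L_j|_{D_j}$. We have
\[
\chi(L_j|_{D_j})=L_j\cdot D_j-\tfrac12D_j\cdot(D_j+K)=\tfrac12c_1(L_j)^2-\tfrac12c_1(L'_j)^2-\tfrac12K\cdot D_j .
\]
Sum over $j$, and note that $\sum D_j=c_1(F)-c_1(F')$ is an integral divisor.
\end{proof}

\subsection{Pull back of filtered bundles}\label{sec:pull}

Let $Y$ be good, and let $N$ be a common denominator of the weights of $\cP$. A cover $\pi\colon Y'\to Y$ is \emph{$N$-divisible} if $Y$ is covered by charts whose equations $t_i$ have $N$-th roots in the function field of $Y'$. Such covers exist, since only finitely many roots have to be adjoined. On $Y'$ the divisors $D_i=\frac1N\pi^*E_i$ are integral. To each weighted frame we attach the frame
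\begin{equation}\label{eq:frame}
\tilde v_j=\prod_it_i^{w_i(v_j)}\,\pi^*v_j .
\end{equation}
By \eqref{eq:compat}, the transition matrices between these frames are regular. So they define an extension $\pi^*\cP$ of $\pi^*V$. The construction is compatible with further covers. Therefore
\begin{equation}\label{eq:neg}
\ch^\varphi(\cP):=\frac{\ch^\varphi(\pi^*\cP)}{\deg\pi}\le0
\end{equation}
is independent of $\pi$. We put $\ch(F,\cP):=\ch^\varphi(F)-\ch^\varphi(\cP)$, which is independent of $\varphi$ by Lemma~\ref{lem:diff}.

\begin{Lemma}\label{lem:restrict}
\mbox{}
\begin{enumerate}
\item[(i)] Suppose that each $E_i$ is dominated by a curve in $Y'$ on whose normalization $\pi^*\cP$ has all slopes in $[-t,t]$. Then $\cP$ is $t$-bounded.
\item[(ii)] If $\operatorname{char}k=0$ and $\cP$ is balanced, then $\pi^*\cP$ is numerically flat.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use adapted frames of the normalized presentation. Let $\Gamma$ be the normalization of an exceptional curve of $Y'$. If $\Gamma$ maps to a point of $Y$, a single frame \eqref{eq:frame} trivializes $\pi^*\cP$ on $\Gamma$.

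Suppose that $\Gamma\to E_i$ is finite of degree $d$. Distinct weights along $E_i$ differ by less than one. Hence a transition coefficient between vectors $\tilde v$ of different $i$-types is divisible by a positive power of $t_i^{1/N}$, and it vanishes on $\Gamma$. We obtain
\[
\pi^*\cP|_\Gamma=\bigoplus_\alpha T_\alpha,\qquad T_\alpha=G'_\alpha\otimes\cO(-w_{i\alpha}\pi^*E_i)|_\Gamma .
\]
Here $G'_\alpha$ is the bundle spanned by the rational sections $\prod_{j\ne i}t_j^{w_j(v)}v$ of the pull back of $G_{i\alpha}$, where $v$ runs through the vectors of $i$-type $\alpha$. A subbundle $S\subset G_{i\alpha}$ determines a subbundle of $T_\alpha$ through its generic fibre. Computing with frames which are also adapted to $S$, we see that this subbundle has degree $d\,\delta(S)$. This proves (i).

In (ii), $T_\alpha$ has degree zero. Suppose that it is not semistable, and pull $G'_\alpha$ back to the Galois closure of $\Gamma\to E_i$. The Galois group multiplies the above frames by roots of unity. So it acts on this bundle and preserves the maximal destabilizing subbundle. The generic fibre of the latter descends to $E_i$. It gives a subbundle $S$ with $\delta(S)>0$, a contradiction.
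\end{proof}

\subsection{Dependence on the weights}

For a flagged extension $F$, define
\begin{equation}\label{eq:Q}
Q(w):=-\sum_{i,\alpha}w_{i\alpha}\deg G_{i\alpha}
+\frac12\sum_{i,\alpha}w_{i\alpha}^2E_i^2\rk G_{i\alpha}
+\frac12\sum_{i,\alpha}\sum_{j,\beta}w_{i\alpha}w_{j\beta}\,m_{j\beta}(G_{i\alpha}).
\end{equation}
For $j\neq i$, the number $m_{j\beta}(G_{i\alpha})$ counts the members of an adapted frame at the node which have $i$-type $\alpha$ and $j$-type $\beta$. Thus it equals $m_{i\alpha}(G_{j\beta})$, and
\begin{equation}\label{eq:grad}
\frac{\partial Q}{\partial w_{i\alpha}}=-\delta(G_{i\alpha}).
\end{equation}
The next proposition is the local form of the usual expression for the parabolic second Chern character \cite[Section~2.3.6]{Mo2}. We include a proof because $Y$ is not projective over $k$.

\begin{Proposition}\label{prop:quad}
If $(F,w)$ is any presentation of $\cP$, then $\ch^\varphi(\cP)=\ch^\varphi(F)+Q(w)$.
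\end{Proposition}

\begin{proof}
Fix the flagged extension and an $N$-divisible cover $\pi$. For weights $w$ in $\frac1N\ZZ$ satisfying \eqref{eq:window}, let $W_w$ be the pull back of the filtered bundle which they define. We have $W_0=\pi^*F$, so the formula holds at $w=0$.

Any such $w$ is joined to $0$ by steps which change one weight by $\pm1/N$ and preserve \eqref{eq:window}. Indeed, for each $i$ we repeatedly lower the first of the largest weights until all are equal, and then shift them one at a time. It is thus enough to compare $w$ with the system $w'$ obtained by raising one weight $w_{i\alpha}$ by $1/N$.

Put $\rho=\rk G_{i\alpha}$. We have $W_{w'}\subset W_w$. The quotient $T$ is a locally free $\cO_{D_i}$-module of rank $\rho$, framed by the vectors $\tilde v$ of $i$-type $\alpha$. Taking determinants of the $(\alpha,\alpha)$ blocks of the transition matrices, we find
\[
\det T\simeq\pi^*\det G_{i\alpha}\otimes\cO_{D_i}\Bigl(-\rho\,w_{i\alpha}\pi^*E_i-\sum_{j,\beta}w_{j\beta}\,m_{j\beta}(G_{i\alpha})\pi^*E_j\Bigr).
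\]
Since $\pi_*D_i=\frac{\deg\pi}NE_i$, it follows that $\deg T=\frac{\deg\pi}N\delta(G_{i\alpha})$. By \eqref{eq:diff} and the formula $\chi(T)=\deg T+\rho\chi(\cO_{D_i})$, we have $\ch(W_w,W_{w'})=\deg T-\frac\rho2D_i^2$. Hence
\[
\frac{\ch^\varphi(W_{w'})-\ch^\varphi(W_w)}{\deg\pi}=-\frac{\delta(G_{i\alpha})}N+\frac{\rho E_i^2}{2N^2}.
\]
By \eqref{eq:Q} and \eqref{eq:grad}, the right side is $Q(w')-Q(w)$.
\end{proof}

\subsection{Estimates of the local Euler characteristic}

In this subsection $Y$ is good, and $C$ denotes constants which depend only on its graph. Fix an effective exceptional divisor $Z$ with $Z\cdot E_i<0$ for all $i$. Its support is $E$.

\begin{Lemma}\label{lem:coh}
Let $W$ be a vector bundle on $Y$ whose slopes on each $E_i$ lie in $[-t,t]$. Then $0\le\chi_x(W)\le C(1+t)^2\rk W$, and $H^1(Y,W(-nZ))=0$ for $n\ge C(1+t)$.
\end{Lemma}

\begin{proof}
Let $B$ be a bundle on a smooth projective curve of genus $g$. Twisting down by points until all slopes are negative, and using Serre duality, we get
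\[
h^0(B)\le\rk B\cdot\max(0,\mu_{\max}(B)+1),\qquad h^1(B)\le\rk B\cdot\max(0,2g-1-\mu_{\min}(B)).
\]
Choose divisors $0=Z_0<Z_1<\dots<Z_a=Z$ with $Z_{l+1}-Z_l=E_{i(l)}$. The sheaves $W(-nZ-Z_l)$, for $n\in\ZZ$ and $0\le l<a$, form a decreasing chain with graded pieces $B_{n,l}=W(-nZ-Z_l)|_{E_{i(l)}}$. The slopes of $B_{n,l}$ differ from $n|Z\cdot E_{i(l)}|$ by at most $t+C$.

The space $H^0(U,W)$ is the union of the spaces $H^0(Y,W(nZ))$. Together with the theorem on formal functions, this gives
\[
\chi_x(W)\le\sum_{n<0,\;l}h^0(B_{n,l})+\sum_{n\ge0,\;l}h^1(B_{n,l}).
\]
The terms vanish for $|n|\ge C(1+t)$, and each is at most $C(1+t)\rk W$. The same argument for $W(-nZ)$ gives the vanishing of $H^1$.
\end{proof}

\begin{Proposition}\label{prop:est}
Let $\cP$ be a $t$-bounded filtered bundle over $V$. For every extension $F$ of $V$ on $Y$,
\[
|u(F)+\ch(F,\cP)|\le C(1+t)^2\rk V .
\]
\end{Proposition}

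\begin{proof}
By Lemma~\ref{lem:diff} the left side does not depend on $F$. Take the bundle $F$ of the normalized presentation, and put $b=\max_i\sum_j|E_i\cdot E_j|$. The weights have absolute value at most one. So \eqref{eq:delta} shows that the slopes of all $G_{i\alpha}$, and therefore those of all $F|_{E_i}$, lie in
\begin{equation}\label{eq:slopes}
[-t-b,\;t+b].
\end{equation}
Lemma~\ref{lem:coh} now bounds $\chi_x(F)$. The number $K\cdot c_1(F)$ is a fixed linear combination of the degrees of the $F|_{E_i}$, and $\ch(F,\cP)=-Q(w)$. Both are at most $C(1+t)\rk V$ in absolute value.
\end{proof}

\section{Existence of balanced filtered bundles}\label{sec:exist}

Fix a good resolution $Y$, a bundle $V$ of rank $r$ on $U$, a flag $\varphi$, and an extension $F^\circ$ of $V$.

\subsection{The maximum is attained}

\begin{Proposition}\label{prop:max}
The function $\ch^\varphi$ attains a maximum on the set of filtered bundles over $V$. The maximum lies in $\ch^\varphi(F^\circ)+\frac1{N_0}\ZZ$, where $N_0$ depends only on $r$ and the graph of $Y$.
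\end{Proposition}

\begin{proof}
For a flagged extension $F$, let $\Sigma$ be the compact polytope of real weights with $-1\le w_{i1}\le\dots\le w_{in_i}\le0$. Put
\[
M(F):=\ch^\varphi(F)+\max_\Sigma Q .
\]
The linear part and the Hessian of $Q$ have integer coefficients. The Hessian is determined by the graph and by the numbers $\rk G_{i\alpha}$ and $m_{j\beta}(G_{i\alpha})$, which are at most $r$. So only finitely many pairs of a polytope and a Hessian occur.

Take a maximum point of $Q$ on $\Sigma$, and the face which contains it in its relative interior. The affine span of the face has a parametrization $w=w^0+By$, where $w^0$ has entries in $\{0,-1\}$ and $B$ has entries in $\{0,1\}$. On this span,
\[
Q=Q(w^0)+\lambda^{\mathsf T}y+\tfrac12y^{\mathsf T}Hy .
\]
Here $Q(w^0)\in\frac12\ZZ$, the vector $\lambda$ is integral, and $H$ belongs to a finite list of integral symmetric matrices. For each $H$ in the list, choose a rational matrix $H^+$ with $HH^+H=H$.

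The maximum point solves $Hy=-\lambda$. At every solution of this equation, $Q$ takes the value $Q(w^0)-\frac12\lambda^{\mathsf T}H^+\lambda$. This is a rational number with bounded denominator. Rational solutions are dense among the real ones, so the maximum on $\Sigma$ is attained at a rational point. By Proposition~\ref{prop:quad}, $M(F)$ is therefore the value of $\ch^\varphi$ at some filtered bundle. In particular $M(F)\le0$ by \eqref{eq:neg}.

By Lemma~\ref{lem:diff}, $\ch^\varphi(F)\in\ch^\varphi(F^\circ)+\frac12\ZZ$. Hence all the numbers $M(F)$ lie in $\ch^\varphi(F^\circ)+\frac1{N_0}\ZZ$ for a suitable $N_0$. Being bounded above, they have a largest member. It is the required maximum, because every filtered bundle has a normalized presentation.
\end{proof}

\subsection{Perturbation at the maximum}

\begin{Proposition}\label{prop:perturb}
A filtered bundle which maximizes $\ch^\varphi$ is balanced.
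\end{Proposition}

\begin{proof}
Let $(F,w)$ be the normalized presentation of such a filtered bundle $\cP$. All the inequalities \eqref{eq:window} are strict. So each $w_{i\alpha}$ can be moved in both directions, and \eqref{eq:grad} gives $\delta(G_{i\alpha})=0$.

Let $0\ne S\subsetneq G_{i\alpha}$ be a subbundle. Insert its preimage in the flag $F_{i,\bullet}$. Give $S$ the weight $w_{i\alpha}-\epsilon$ and $G_{i\alpha}/S$ the weight $w_{i\alpha}$, and keep the other weights. For small rational $\epsilon\ge0$ this is a presentation of a filtered bundle $\cP^{(\epsilon)}$, and $\cP^{(0)}=\cP$. Proposition~\ref{prop:quad} and \eqref{eq:grad}, applied to the refined flags, give
\[
\ch^\varphi(\cP^{(\epsilon)})=\ch^\varphi(\cP)+\epsilon\,\delta(S)+\tfrac12\epsilon^2E_i^2\rk S .
\]
Hence $\delta(S)\le0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}

The existence follows from Propositions~\ref{prop:max} and~\ref{prop:perturb}. In characteristic zero, the pull back to an $N$-divisible cover is numerically flat by Lemma~\ref{lem:restrict}. It remains to prove the uniqueness.

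Let $W$ be a numerically flat bundle on a good resolution. We claim that every section of $W$ outside the exceptional curve extends. If its divisor of poles $D$ is not zero, then $D^2<0$. So some component $\Gamma$ of $D$ has $D\cdot\Gamma<0$. The section then induces a non-zero section of $W(D)|_\Gamma$, which is semistable of negative degree. This is impossible.

Let $\cP$ and $\cP'$ be balanced. On a common good divisible cover, apply the claim to the identity of $\pi^*V$ as a section of $\mathcal Hom(\pi^*\cP,\pi^*\cP')$, and also in the opposite direction. We obtain $\pi^*\cP=\pi^*\cP'$. By \eqref{eq:frame}, the weighted frames of $\cP$ and $\cP'$ satisfy \eqref{eq:compat}. Thus $\cP=\cP'$. \qed

\section{The local Riemann--Roch theorem}

In this section $\operatorname{char}k=0$.

\subsection{The numerically flat case}

\begin{Proposition}\label{prop:zero}
If $W$ is a numerically flat bundle on a good resolution $Y$, then $\ch_2(W)=0$.
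\end{Proposition}

\begin{proof}
By definition $\ch_2(W)\le0$, and the case of rank one is clear. Let $r=\rk W\ge2$. Let $\sigma\colon\Fl\to Y$ be the bundle of full flags of $W$, of relative dimension $m$. Let $W_\bullet$ be the universal flag, with quotients $L_1,\dots,L_r$. Put $\Fl_i=\sigma^{-1}(E_i)$.

The line bundle $M=\bigotimes_{j=1}^{r-1}\det(\sigma^*W/W_j)$ is $\sigma$-ample. It is a quotient of a tensor power of $\sigma^*W$, and $W|_{E_i}$ is nef. So $M$ is nef on each $\Fl_i$. Let $B=\cO(-Z)$, which has positive degree on each $E_i$. For every $n\ge1$, the line bundle $M^n\otimes\sigma^*B$ is ample on each $\Fl_i$, and hence ample over $X$.

Embed $\Fl$ in a projective space over $A$ by the $a$-th power of this line bundle, for a large $a$. Let $Y'$ be its intersection with $m$ general hyperplanes with coefficients in $k$. By Bertini's theorem, each $\Gamma_i=Y'\cap\Fl_i$ is a smooth connected curve, cut out transversally. So $Y'$ is regular of dimension two at its closed points, and hence it is regular. The curve $\Gamma_i$ meets every fibre of $\Fl_i\to E_i$. It follows that $\Gamma_i\to E_i$ is finite and that $\bigcup\Gamma_i$ is connected. Thus $Y'$ is connected, and $\pi\colon Y'\to Y$ is a finite cover whose exceptional curves are exactly the $\Gamma_i$.

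On $\Fl_i$, a monomial of degree $m+1$ in the classes of the $L_j$ is a universal multiple of $\deg W|_{E_i}=0$. Writing $\int$ for the degree on a fibre of $\sigma$, we obtain
\[
L_j\cdot\Gamma_i=a^m\,m\,n^{m-1}(B\cdot E_i)\int L_jM^{m-1},\qquad
\pi^*B\cdot\Gamma_i=a^mn^m(B\cdot E_i)\int M^m .
\]
Their ratio is $\kappa_j/n$, where $\kappa_j$ depends only on $j$ and $r$. So $c_1(L_j|_{Y'})=-\frac{\kappa_j}n\pi^*Z$, and
\[
\ch_2(W)\ge\frac{Z^2}{2n^2}\sum_j\kappa_j^2 .
\]
Now let $n\to\infty$.
\end{proof}

\subsection{The general case}

\begin{Proposition}\label{prop:compute}
Let $F$ be an extension of $V$ on a resolution $Y$. Let $\pi\colon Y'\to Y$ be a good cover on which $\pi^*V$ has a numerically flat extension $W$. Then
\[
\ch_2(F)=\frac{\ch(\pi^*F,W)}{\deg\pi}.
\]
In particular, if $Y$ is good and $\cP$ is the balanced filtered bundle over $V$, then $\ch_2(F)=\ch(F,\cP)$.
\end{Proposition}

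\begin{proof}
The quantity in Definition~\ref{def:c2} does not change when a filtration is pulled back to a further cover. So we may restrict to covers of the form $\pi\tau$, where $\tau\colon Y''\to Y'$. For any flag $\psi$ over the function field of $Y''$, Lemma~\ref{lem:diff} gives
\[
\frac{\ch^\psi(\tau^*\pi^*F)}{\deg\tau}=\ch(\pi^*F,W)+\frac{\ch^\psi(\tau^*W)}{\deg\tau}.
\]
The supremum of the last term is zero by Proposition~\ref{prop:zero}.
\end{proof}

\begin{Theorem}\label{thm:RR}
Let $F$ be a vector bundle of rank $r$ on a resolution of $X$. The number $a_x(F):=u(F)+\ch_2(F)$ depends only on $V=F|_U$. It satisfies $|a_x(F)|\le Cr$, where $C$ depends only on $X$. The numbers $a_x(F)$ and $c_2(F)$ are rational, with denominators bounded in terms of $r$ and $X$.
\end{Theorem}

\begin{proof}
Both $u$ and $\ch_2$ are unchanged by blow ups. By Proposition~\ref{prop:compute}, two extensions on the same resolution satisfy $\ch_2(F)-\ch_2(F')=\ch(F,F')$. So the first assertion follows from Lemma~\ref{lem:diff}.

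We may therefore compute $a_x(F)$ on one fixed good resolution. There it equals $u(F)+\ch(F,\cP)$, and Proposition~\ref{prop:est} with $t=0$ gives the bound. The balanced filtered bundle is the one which maximizes $\ch^\varphi$. Hence $\ch(F,\cP)\in\frac1{N_0}\ZZ$ by Proposition~\ref{prop:max}. Finally, on any resolution the denominators of $c_1(F)^2$ and $K\cdot c_1(F)$ divide $|\det(E_i\cdot E_j)|$, which is invariant under blow ups. This bounds first the denominator of $a_x(F)$, and then that of $c_2(F)$.
\end{proof}

\subsection{Symmetric powers}

\begin{Proposition}\label{prop:sym}
For a vector bundle $F$ of rank $r$ on a resolution,
\[
\ch_2(\Sym^nF)=\binom{n+r}{r+1}\ch_2(F)+\frac12\binom{n+r-1}{r+1}c_1(F)^2 .
\]
\end{Proposition}

\begin{proof}
Take $\pi$ and $W$ as in Proposition~\ref{prop:compute}. We may assume that a flag $\varphi$ extends to both $\pi^*F$ and $W$. Let $\xi_j$ and $\eta_j$ be the first Chern classes of the respective graded pieces. Then $\sum\xi_j=\pi^*c_1(F)$ and $\sum\eta_j=0$. The bundle $\Sym^nW$ is numerically flat. The flag $\varphi$ induces a flag of $\Sym^nV$ whose graded pieces are indexed by the monomials $\nu\in\ZZ_{\ge0}^r$ of degree $n$. Therefore
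\[
\deg\pi\cdot\ch_2(\Sym^nF)=\frac12\sum_{|\nu|=n}\Bigl(\bigl(\textstyle\sum_j\nu_j\xi_j\bigr)^2-\bigl(\sum_j\nu_j\eta_j\bigr)^2\Bigr).
\]
The claim follows from the identity
\[
\sum_{|\nu|=n}\Bigl(\sum_j\nu_j\xi_j\Bigr)^2=\binom{n+r}{r+1}\sum_j\xi_j^2+\binom{n+r-1}{r+1}\Bigl(\sum_j\xi_j\Bigr)^2 . \qedhere
\]
\end{proof}

\begin{Corollary}\label{cor:wahl}
For all $n\geq 0$, the number $\chi_x(\Sym^nF)$ differs from
\[
-\binom{n+r}{r+1}\ch_2(F)-\frac12\binom{n+r-1}{r+1}c_1(F)^2+\frac12\binom{n+r-1}{r}K\cdot c_1(F)
\]
by at most $C\binom{n+r-1}{r-1}$, where $C$ depends only on $X$.
\end{Corollary}

\begin{proof}
Apply Theorem~\ref{thm:RR} to $\Sym^nF$. Use Proposition~\ref{prop:sym} and $c_1(\Sym^nF)=\binom{n+r-1}rc_1(F)$.
\end{proof}

The coefficient of $n^{r+1}$ is $(c_2(F)-c_1(F)^2)/(r+1)!$. This completes the proof of Theorem~\ref{thm:main}.

\section{Normal projective surfaces}

In this section $X$ is a normal complex projective surface, $H$ is an ample Cartier divisor, and $\cE$ is a reflexive sheaf of rank $r$. Let $f\colon Y\to X$ be a resolution which is good over each singular point. Let $F$ be a vector bundle on $Y$ which agrees with $\cE$ over $X_{\mathrm{reg}}$. We now write $c_1(x,F)$ and $\ch_2(x,F)$ for the local classes. Following \cite{W1,L1}, set
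\[
\ch_2(\cE):=\ch_2(F)-\sum_x\ch_2(x,F).
\]
Intersections of Weil divisors are those of Mumford.

\begin{Corollary}
The number $\ch_2(\cE)$ is rational, and the following hold.
\begin{enumerate}
\item[(i)] We have $|\chi(X,\cE)-\ch_2(\cE)+\frac12K_X\cdot c_1(\cE)|\le Cr$, where $C$ depends only on $X$.
\item[(ii)] If $\cE$ is $\mu_H$-semistable, then $2r\ch_2(\cE)\le c_1(\cE)^2$.
\item[(iii)] If $\cE$ is $\mu_H$-stable and $c_1(\cE)\cdot H=\ch_2(\cE)=0$, then $\cE|_{X_{\mathrm{reg}}}$ is unitary flat.
\end{enumerate}
\end{Corollary}

\begin{proof}
We have $\chi(X,\cE)=\chi(Y,F)+\sum_x\chi_x(F)$ and $c_1(F)=f^*c_1(\cE)+\sum_xc_1(x,F)$. By the Riemann--Roch theorem on $Y$, the expression in (i) equals $r\chi(\cO_Y)+\sum_xa_x(F)$. So Theorem~\ref{thm:RR} gives (i) and the rationality. It also shows that $\ch_2(\cE)$ is independent of $Y$ and $F$.

A local extension lies between $F(-nE)$ and $F(nE)$ for some $n$, so it comes from a bundle on $Y$. We may thus take for $F$ the bundle of the normalized presentations of the balanced filtered bundles. This gives a filtered bundle $\cP$ on $(Y,E)$. Its parabolic first Chern class has degree $\sum_\alpha\delta(G_{i\alpha})=0$ on each $E_i$, so it equals $f^*c_1(\cE)$. By Propositions~\ref{prop:quad} and~\ref{prop:compute}, its parabolic second Chern character equals $\ch_2(\cE)$.

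For (ii), adjoin roots as in Section~\ref{sec:pull} to obtain a generically finite morphism $\pi\colon Y'\to Y$ from a smooth projective surface. The bundle $W=\pi^*\cP$ has $c_1(W)=\pi^*f^*c_1(\cE)$. By \eqref{eq:diff} and the Riemann--Roch theorem on $Y'$, it has $\ch_2(W)=\deg\pi\cdot\ch_2(\cE)$. Semistability is preserved by finite covers of normal surfaces, so $W$ is semistable for the nef and big divisor $\pi^*f^*H$. Bogomolov's instability theorem \cite[Theorem~7.3.3]{HL} gives the inequality.

For (iii), fix an ample divisor $L_0=af^*H-Z$ with $Z$ exceptional. Every saturated filtered subsheaf of $\cP$ of intermediate rank has degree at most $-1$ with respect to $f^*H$. The degrees of these subsheaves with respect to $L_0$ are bounded above. Hence $\cP$ is stable of degree zero with respect to $L_0+mf^*H$ for large $m$. The Kobayashi--Hitchin correspondence \cite[Theorem~1.1]{Mo2}, with zero Higgs field, says that a stable filtered bundle of degree zero with $\ch_2=0$ has an adapted flat Hermitian metric. This proves (iii).
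\end{proof}

\section{Hilbert--Kunz multiplicities in dimension two}

\subsection{The syzygy bundle}

We return to the local setting of Section~\ref{sec:def}. Let $I=(f_1,\dots,f_m)\subset A$ be primary to the maximal ideal. Choose a good resolution on which $I\cO_Y=\cO(-D)$ is invertible. Define a vector bundle $F$ by
\begin{equation}\label{eq:syz}
0\longrightarrow F\longrightarrow\cO_Y^{\oplus m}\xrightarrow{(f_1,\dots,f_m)}\cO(-D)\longrightarrow0 .
\end{equation}
In characteristic $p$, let $\Fr$ be the absolute Frobenius morphism, and put $F_q=(\Fr^e)^*F$ for $q=p^e$. Frobenius pull back raises line bundles to the $p$-th power. So it multiplies the numbers $\ch(F,F')$ by $p^2$.

\begin{Lemma}\label{lem:length}
In characteristic $p$,
\[
\ell(A/I^{[q]})=u(F_q)-\tfrac12q^2D^2-(m-1)\chi_x(\cO_Y).
\]
\end{Lemma}

\begin{proof}
Pull back \eqref{eq:syz} by $\Fr^e$. Since $A$ is normal, both $H^0(Y,F_q)$ and $H^0(U,F_q)$ are the module of relations among the $f_j^q$. Thus $\chi_x(F_q)=h^1(F_q)$. The exact sequence
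\[
0\to H^0(\cO(-qD))/I^{[q]}\to H^1(F_q)\to H^1(\cO_Y)^{\oplus m}\to H^1(\cO(-qD))\to0
\]
gives $\ell(A/I^{[q]})=\chi_x(F_q)+\chi_x(\cO(-qD))-m\chi_x(\cO_Y)$. Because $c_1(F_q)=qD$, we may replace $\chi_x$ by $u$ in the first two terms. Finally, $u(\cO(-qD))=\chi_x(\cO_Y)-\frac12q^2D^2$ by Lemma~\ref{lem:diff}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}}\label{sec:limit}

We use the following bound \cite[Corollary~2.5]{L3}. Let $B$ be a semistable bundle of rank $r$ and degree zero on a smooth projective curve of genus $g$ in characteristic $p$. Then the slopes of $(\Fr^e)^*B$ have absolute value at most
\begin{equation}\label{eq:langer}
(r-1)\max(2g-2,0)\,p^{e-1}.
\end{equation}

\subsubsection{The normal case}

Let $A$ be the Henselization of $R_{\mathfrak m}$. Let $F$ be as in \eqref{eq:syz}, and let $\cP$ be the balanced filtered bundle over $F|_U$. Put
\[
e_\infty(I):=-\tfrac12D^2-\ch_2(F)=c_2(F)-D^2 .
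\]
This is rational by Theorem~\ref{thm:RR}.

We may construct $Y$ and $F$ over a Zariski neighbourhood of $\mathfrak m$. The bundle of the normalized presentation of $\cP$ lies between $F(-nE)$ and $F(nE)$ for some $n$. So it is defined there too, and so are its flags and a finite family of adapted frames. Using algebraic equations $t_i$, we also obtain a good $N$-divisible cover $\pi$ which comes from an algebraic one.

Enlarge $S$ so that all these data are defined over it. This is harmless, since lengths are unchanged by extension of the ground field. By generic flatness and the openness of semistability, we can shrink $\Spec S$ so that the following hold on the geometric fibre at each closed point $s$.
\begin{itemize}
\item The germ is normal, and $Y_s$ and $Y'_s$ are good, with the same graphs as $Y$ and $Y'$.
\item We have $\ch(F_s,\cP_s)=\ch(F,\cP)=\ch_2(F)$. Indeed, by \eqref{eq:diff} and Proposition~\ref{prop:quad}, this number is determined by ranks, degrees and Euler characteristics of finitely many sheaves supported on the exceptional curve.
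\item The bundle $\pi_s^*\cP_s$ is semistable of degree zero on each exceptional curve.
\end{itemize}

Pull back the weighted frames of $\cP_s$ by $\Fr^e$, and multiply their weights by $q$. The transition coefficients are raised to the $q$-th power, so \eqref{eq:compat} still holds. We get a filtered bundle $\cP_{s,q}$ with $\pi_s^*\cP_{s,q}=(\Fr^e)^*\pi_s^*\cP_s$. Therefore $\ch(F_{s,q},\cP_{s,q})=q^2\ch_2(F)$.

By \eqref{eq:langer} and Lemma~\ref{lem:restrict}(i), $\cP_{s,q}$ is $(Cq/p)$-bounded, with $C$ independent of $s$ and $q$. For $q\ge p$, Proposition~\ref{prop:est} gives
\[
|u(F_{s,q})+q^2\ch_2(F)|\le C'(q/p)^2 .
\]
The numbers $\chi_x(\cO_{Y_s})$ are bounded by Lemma~\ref{lem:coh}. So Lemma~\ref{lem:length} yields
\[
\bigl|\ell(R_s/I_s^{[q]})-e_\infty(I)q^2\bigr|\le C''(q/p)^2 .
\]
Divide by $q^2$. Letting $q\to\infty$ gives the estimate for $\eHK(I_s)$.

\subsubsection{The general case}

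The Hilbert--Kunz multiplicity of modules is additive in exact sequences, and it vanishes on modules of dimension less than two \cite{Mon}. Choose a filtration of $R$ with quotients $R/\mathfrak p$, where the $\mathfrak p$ are primes. Embed each two-dimensional quotient in its normalization; the cokernel has dimension less than two. These exact sequences specialize to the fibres over a dense open subset of $\Spec S$, after enlarging $S$. Hence $\eHK(I_s)$ is a fixed finite sum of Hilbert--Kunz multiplicities at points of normal surfaces. The normal case applies to each term. \qed

\subsection{Proof of Theorem~\ref{thm:finite}}\label{sec:finite}

By completion and the same additivity, we may assume that $R$ is complete and normal, with finite coefficient field $k_0$. Let $k$ be an algebraic closure of $k_0$, and put $A=R\otimes_{k_0}k$. After a finite extension of $k_0$, the resolution $Y$, its curves $E_i$ and the sequence \eqref{eq:syz} are defined over $R$. We say that such objects are defined over $k_0$.

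The next lemma can also be obtained from the Dieterich--Yoshino reduction of Cohen--Macaulay modules modulo parameters \cite[Chapter~6]{Yo}. We derive it from Section~\ref{sec:exist}.

\begin{Lemma}\label{lem:finite}
There are only finitely many isomorphism classes of vector bundles of rank $r$ on $U$ which are defined over $k_0$.
\end{Lemma}

\begin{proof}
Let $V$ be such a bundle. Repeat the proofs of Propositions~\ref{prop:max} and~\ref{prop:perturb}, using only flagged extensions defined over $k_0$. We obtain a normalized presentation over $k_0$ with $\delta(G_{i\alpha})=0$, and with $\delta(S)\le0$ for all subbundles $S$ defined over $k_0$. Harder--Narasimhan filtrations are defined over $k_0$. So, as in \eqref{eq:slopes}, $V$ has an extension $W$ over $k_0$ whose slopes on each $E_i$ lie in $[-b,b]$.

On a smooth projective curve over a finite field, there are finitely many bundles of given rank with bounded slopes. There are finitely many ways to glue them at the nodes of $E$. Each step from $E$ to $nZ$ through square-zero thickenings allows only finitely many lifts, because the relevant group $H^1$ is finite. Thus, for fixed $n$, there are finitely many possibilities for $W|_{nZ}$.

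For two such bundles $W$ and $W'$, the restrictions of $\mathcal Hom(W,W')$ to the $E_i$ lie in a finite set. By Lemma~\ref{lem:coh}, there is one $n\geq1$ such that $H^1(Y,\mathcal Hom(W,W')(-nZ))=0$ for all $W$ and $W'$. An isomorphism on $nZ$ then lifts to a morphism on $Y$. The lift is an isomorphism at all closed points, and hence everywhere.
\end{proof}

For a vector bundle $W$ on $Y$, consider the rational number $u(\Fr^*W)-p^2u(W)$. By Lemma~\ref{lem:diff}, it depends only on the isomorphism class of $W|_U$. By Lemma~\ref{lem:finite}, the sequence of isomorphism classes of the bundles $F_{p^e}|_U$ is eventually periodic. Hence
\[
\gamma_e:=u(F_{p^{e+1}})-p^2u(F_{p^e})
\]
is an eventually periodic sequence of rational numbers. Solving this recursion, we obtain
\[
u(F_{p^e})=p^{2e}\Bigl(u(F)+\sum_{j\ge0}\frac{\gamma_j}{p^{2j+2}}\Bigr)-\sum_{j\ge0}\frac{\gamma_{e+j}}{p^{2j+2}} .
\]
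The coefficient of $p^{2e}$ is rational, and the last sum is eventually periodic in $e$. The theorem now follows from Lemma~\ref{lem:length}. \qed

\end{document}
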